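\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\Q_{\ell}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Map}{\longrightarrow}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{theorem1}[subsection]{Theorem}
\newtheorem{lemma1}[subsection]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[Positivity and parity]{Positivity and parity in Jordan blocks of Frobenius}
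\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Tate conjecture over a finite field forces every Jordan block of Frobenius on the cohomology of a proper smooth variety to have odd size. The hypothesis is only that the cycle class map onto the Tate classes is bijective at one prime, or surjective at all primes. It follows that this form of the conjecture implies that the Hecke polynomials of newforms of weight at least two have distinct roots. The proof rests on an unconditional Hodge-Riemann inequality for algebraic classes. We also show that the analogous parity statement for open varieties is equivalent to the semisimplicity of Frobenius.
\end{abstract}

\maketitle

Let $X$ be a projective smooth variety over a number field. Two things are expected of the Galois action on its $\ell$-adic cohomology: that the invariant classes are spanned by algebraic cycles (Tate), and that the action is semisimple (Grothendieck and Serre). Moonen \cite{moonen} proved that the first, assumed for all varieties, implies the second. The splittings in his proof come from the Hodge-Riemann relations.

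Over a finite field $\Fq$, semisimplicity says that all Jordan blocks of Frobenius have size one. It is known to follow from the Tate conjecture \textit{together with} the equality of numerical and homological equivalence (\cite[Th. 2]{moonen}; see also \cite[Th. 2.9]{tate}). Whether the second hypothesis can be dropped is an open question, discussed in \cite{moonen} and \cite{andre}.

What is known without it is a matter of parity. Suh \cite{suh} proved that for $X$ proper and smooth and $i$ odd, each of $\pm\sqrt{q^i}$ has even multiplicity as an eigenvalue on $H^i(X)$. Sun and Zheng \cite{sunzheng} refined this: for any $i$, the number of Jordan blocks of size $m$ belonging to either of these two eigenvalues is even when $i+m$ is even. These theorems do not exclude any block, and concern only the real eigenvalues.

We show here (Theorem \ref{thm_main}) that the Tate conjecture excludes \textit{all blocks of even size}, for every eigenvalue and in every degree. Such a block would produce a central simple $\Q$-algebra of correspondences with an involution that is both symplectic and positive. An algebra of this kind is not split, whereas the Tate conjecture splits it. The argument is a relative of Serre's observation on the endomorphisms of a supersingular elliptic curve. In rank two it gives semisimplicity, and so removes that hypothesis from a theorem of Coleman and Edixhoven, leaving only the existence of cycles (Corollary \ref{cor_hecke}).

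The positivity we need is the inequality in Grothendieck's standard conjecture of Hodge type. That conjecture is classical for surfaces, is due to Ancona \cite{ancona} for abelian fourfolds, and has recently been obtained for all abelian varieties (see \cite{milne26}). We need the inequality for arbitrary varieties, and we deduce it from the hard Lefschetz theorem (Theorem \ref{thm_pos}).

We \textit{do not} obtain the full analogue of Moonen's theorem: blocks of size $3, 5, \dots$ are not excluded. Theorem \ref{thm_open} shows that excluding them is the same as extending our parity statement to open varieties.

\section{Theorems of Deligne and of Katz-Messing}

Cycles have rational coefficients, and a cohomology class is \textbf{algebraic} if it is the class of such a cycle. Over an algebraically closed field, $H^{\ast}$ means $\Ql$-cohomology for a prime $\ell$ invertible in the field. There we omit Tate twists, and we use the same letter for a subvariety and its class. Smooth varieties are taken to be equidimensional.

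\begin{theorem1}[Deligne]
\label{thm_hl}
Let $Y$ be a projective smooth variety of dimension $j+n$ over an algebraically closed field, and let $D_1, \dots, D_n$ be ample $\Q$-divisors. Then multiplication by $D_1\cdots D_n$ is an isomorphism $H^j(Y) \Map H^{j+2n}(Y)$.
\end{theorem1}
For equal $D_i$ this is \cite[Th. 4.1.1]{weil2}. In general, rescale the $D_i$ and take a smooth complete intersection $S$ of $D_2, \dots, D_n$. The map factors as $H^j(Y) \to H^j(S) \to H^{j+2}(S) \to H^{j+2n}(Y)$. The outer arrows are bijective by weak Lefschetz and duality, and the middle one by hard Lefschetz.

Now let $k=\Fq$ with $q=p^e$, and let $Y/k$ be projective and smooth of dimension $d$. For $\ell\neq p$ put $H^i_{\ell}(Y) = H^i(Y_{\bar k}, \Ql)$. Let $H^i_p(Y)$ be the crystalline cohomology with coefficients in $K=W(k)[1/p]$. It has a semilinear Frobenius $F$, and $\Frob_q = F^e$; for cycle classes see \cite{gm}. A \textbf{Tate class} is an element $x\in H^{2r}_{\ell}(Y)$ with $\Frob_q\, x = q^r x$ if $\ell \neq p$, and with $Fx = p^r x$ if $\ell = p$. The Tate classes form a $\Ql$-vector space. It contains the $\Q$-vector space $A^r_{\ell}(Y)$ of classes of cycles defined over $k$. As in \cite{tate}, consider the statements:
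\begin{itemize}
\item[$T_{\ell}(Y)$:] for all $r$, the space $A^r_{\ell}(Y)\otimes_{\Q}\Ql$ maps onto the Tate classes;
\item[$I_{\ell}(Y)$:] for all $r$, this map is injective.
\end{itemize}

\begin{theorem1}[Katz-Messing, {\cite{km}}]
\label{thm_km}
The hard Lefschetz theorem holds for $H^{\ast}_p$. The K\"unneth projectors of $Y$ are given by polynomials in $\Frob_q$ with rational coefficients, the same for all $\ell$. The characteristic polynomial on $H^i_{\ell}(Y)$ of an algebraic correspondence of degree $0$ has rational coefficients and is independent of $\ell$. Here $\ell = p$ is allowed.
\end{theorem1}

Fix a very ample class $h$ on $Y$. The following consequence is well known (\textit{cf.} \cite{kleiman}, \cite{tate}).

\begin{lemma1}
\label{lem_inverse}
If $T_{\ell}(Y\times Y)$ holds for one prime $\ell$, then for each $i\le d$ there is an algebraic correspondence $\Lambda_i$ which, for every prime $\ell'$, inverts $h^{d-i}: H^i_{\ell'}(Y) \Map H^{2d-i}_{\ell'}(Y)$ and is zero in the other degrees.
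\end{lemma1}
\begin{proof}
The inverse at $\ell$ is a Tate class, so it is a $\Ql$-linear combination of algebraic correspondences. Since rational points are Zariski dense in affine space, there is an algebraic $\theta$ such that $\theta\circ h^{d-i}$ is invertible on $H^i_{\ell}(Y)$. Now apply Theorem \ref{thm_km} and the Cayley-Hamilton theorem to $\theta\circ h^{d-i}$.
\end{proof}

\numberwithin{equation}{subsection}

\section{Positivity and parity for proper smooth varieties}

The first two subsections prove the positivity statement. They use no conjecture, and the ground field in them is algebraically closed, of any characteristic. We then return to finite fields for the main theorem.

\subsection{Eigenvalues of an effective divisor}

\begin{proposition}
\label{prop_eigen}
Let $W$ be a projective smooth variety of dimension $j+1$, $L$ an ample $\Q$-divisor, and $E \subset W$ a smooth divisor. Suppose that $w\in H^j(W)$ is nonzero and that $\mu\in\Q$ satisfies
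$$
E\cdot w = \mu\, L\cdot w, \qquad (L\cdot w)|_E = 0 .
$$
Then $\mu\ge 0$.
\end{proposition}

The idea is that on $w$, the classes $E$ and $L$ behave like a point and a line bundle of degree $1/\mu$ on $\bP^1$. As in Deligne's proof of the Weil conjectures, a wrong sign is amplified by passing to a high power.

\begin{proof}
Suppose that $\mu<0$. Choose $n\ge 2$ so large that $L+\epsilon E$ is ample for $\epsilon = -2/(n\mu)$. Write $L_i$, $E_i$, $w_i$ for the pullbacks from the $i$-th factor of $W^n$. Let $Y\Map W^n$ be obtained by blowing up the strict transforms of the intersections $\bigcap_{i\in J} E_i$, in order of decreasing $|J|$. \'Etale locally this is the toric modification given by the barycentric subdivision of an orthant. So $Y$ is projective and smooth, and has a smooth divisor $D_J$ for each nonempty $J\subseteq \{1, \dots, n\}$. Moreover $D_I\cap D_J = \emptyset$ unless $I$ and $J$ are nested, and on $Y$ we have $E_i = \sum_{J\ni i} D_J$.

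The same construction applied to $(\bP^1, 0)$ gives a projective smooth toric variety $S$ of dimension $n$, the stellahedral variety. Its boundary divisors are the $d_J$ corresponding to the $D_J$, and the divisors $t_i$ on which the $i$-th coordinate $s_i$ is infinite. By the presentation of Danilov and Jurkiewicz \cite[\S 5.2]{fulton}, the rational Chow ring of $S$ is the quotient of the polynomial ring $\Q[d_J, t_i]$ by the elements
\begin{equation}
\label{relations}
d_I d_J \ \ (I, J \mbox{ not nested}), \qquad t_i d_J \ \ (i\in J), \qquad t_i - \sum_{J\ni i} d_J .
\end{equation}
Its part of degree $n$ is the line spanned by $t_1\cdots t_n$, the class of a point.

Let this polynomial ring act on $H^{\ast}(Y)$ through $d_J\mapsto D_J$ and $t_i\mapsto \mu L_i$. Put $x = w_1\cdots w_n$, a nonzero element of $H^{jn}(Y)$. Each element of (\ref{relations}) kills $x$. This is clear for the first kind. For the second, the $i$-th projection maps $D_J$ into $E$, so $L_i w_i$ restricts to zero on $D_J$. For the third, $\mu L_i w_i = E_i w_i$. Hence, for any linear forms $\lambda_1, \dots, \lambda_n$ in $\Q[d_J, t_i]$,
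\begin{equation}
\label{transfer}
\lambda_1\cdots\lambda_n\cdot x = \deg_S(\lambda_1\cdots\lambda_n)\; t_1\cdots t_n\cdot x .
\end{equation}

Let $\calK$ be the set of rational linear forms whose image is ample on $Y$. It is convex over $\Q$. It is nonempty, because the exceptional divisors of $Y\Map W^n$ are among the $D_J$. By Theorem \ref{thm_hl} and (\ref{transfer}), the multilinear function $\deg_S(\lambda_1\cdots\lambda_n)$ has no zero on $\calK^n$. Its sign is therefore constant there: we can change one argument at a time, and an affine function with rational coefficients that changes sign on a segment has a \textit{rational} zero on it. Since nef classes are limits of ample ones, $\deg_S(\lambda^n)$ and $\deg_S(\lambda'^n)$ cannot have strictly opposite signs if $\lambda$ and $\lambda'$ have nef images on $Y$.

We take
$$
\lambda = \mu^{-1}\sum_i t_i, \qquad \lambda' = \lambda+\epsilon\xi, \qquad \mbox{where } \xi = \sum_J d_J .
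$$
The image of $\lambda$ is the nef class $\sum L_i$. The effective divisors $\sum_J D_J - E_i = \sum_{J\not\ni i} D_J$ have no common point. Indeed, the $J$ for which $D_J$ contains a given point form a chain, and we may choose $i$ in its smallest member. So any irreducible curve in $Y$ meets one of these divisors nonnegatively. On that curve the degree of the image of $\lambda'$ is at least that of $L_i+\epsilon E_i$. Thus the image of $\lambda'$ is nef as well.

It remains to compute on $S$. By the same remark on chains, $\xi$ is the pullback of a hyperplane under the morphism $(1:s_1^{-1}:\cdots:s_n^{-1})$ from $S$ to $\bP^n$. This morphism maps the intersection of any $n-m$ distinct $t_i$ birationally onto a linear subspace of dimension $m$. As $t_i^2=0$, we get $\deg_S(\xi^m\lambda^{n-m}) = \mu^{m-n}\, n!/m!$. Hence
$$
\frac{\deg_S(\lambda'^n)}{\deg_S(\lambda^n)} = \sum_{m=0}^n (-1)^m a_m, \qquad a_m = \binom{n}{m}\frac{(2/n)^m}{m!} .
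$$
We have $a_{m+1}/a_m\le 2/(m+1)^2<1$ for $1\le m<n$. So the sum is at most $a_0-a_1+a_2 = 1-2+(n-1)/n<0$, a contradiction.
\end{proof}

\subsection{Primitive classes}

\begin{theorem}
\label{thm_pos}
Let $X$ be a projective smooth variety of dimension $2r$, $h$ an ample class, and $z\in H^{2r}(X)$ an algebraic class with $h\cdot z=0$. Then $(-1)^r z^2\ge 0$.
\end{theorem}

We may assume that $X$ is connected, that $r\ge 1$, and that $h$ is very ample. We will construct $(W, E, L, w)$ as in Proposition \ref{prop_eigen}, in which $E$ consists of two copies of $X$ and $\mu$ has the sign of $(-1)^r z^2$. The first step is a case of Kleiman's smoothing of cycles \cite{kleiman2}. The second, which forces nodes on a hypersurface by making it contain a subvariety of large dimension, is familiar from \cite{thomas}.

\begin{lemma}
\label{lem_smooth}
After replacing $z$ by a nonzero multiple, there is a connected smooth subvariety $Z\subset X$ of class $z+bh^r$, with $b\in\Q$.
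\end{lemma}
\begin{proof}
The Chern character identifies $K_0(X)_{\Q}$ with the rational Chow ring. So $mz = \ch(\calE_1)-\ch(\calE_2)$ for some $m>0$ and some vector bundles $\calE_i$. Add to $\calE_1$ the kernel of a surjection $\calO(-a)^s\Map\calE_2$ with $s\ge 2$, and twist the sum by a high power of $\calO(1)$. Since $hz=0$, we obtain a bundle $\calE$ of rank $s$ with $\ch(\calE) = mz+s\exp(ch)$ for some integer $c$, and whose tautological class $\eta$ on $\bP(\calE)$ is very ample.

The intersection of $r+s-1$ general members of $|\eta|$ is smooth and connected of dimension $r$. It meets each fibre over $X$ in a linear space. It contains no line of a fibre, because these lines depend on $2r+2s-4 < 2(r+s-1)$ parameters. So it maps isomorphically onto a subvariety $Z$ of $X$. The class of $Z$ is the push-forward of $\eta^{r+s-1}$. This is the part of codimension $r$ of $\exp\bigl(\sum_{i\ge1}(i-1)!\,\ch_i(\calE)\bigr)$, and has the form $(r-1)!\,mz+bh^r$.
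\end{proof}

Let $C$ be the projective cone over $X$, with vertex $o$, and let $\Gamma\subset C$ be the cone over $Z$. Blowing up $o$ gives a $\bP^1$-bundle $P\Map X$, whose exceptional divisor is a copy of $X$ with normal class $-h$. Let $H$ be the pullback of the hyperplane class of $C$. Fix $N\ge 1$ such that the homogeneous ideal of $\Gamma$ is generated in degrees $\le N$.

Let $f$ be the generic form of degree $N$, and $g$ the generic form of degree $2N$ vanishing on $\Gamma$. We work over an algebraic closure of the function field of the space of pairs $(f,g)$, and we denote by $G$ the Galois group. In the total space of $\calO_P(NH)$, consider the double cover of $P$ given by
$$
W_0:\quad t(t-f) = g ,
$$
with its involution $\sigma: t\mapsto f-t$. Since $g(o)=0\neq f(o)$, the cover is \'etale over the exceptional divisor. The preimage of that divisor is $E=E'\sqcup E''$, where $t=0$ on $E'$ and $t=f$ on $E''$.

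\begin{lemma}
\label{lem_nodes}
The singular points of $W_0$ are finitely many ordinary double points. They are fixed by $\sigma$, and any two of them are conjugate under $G$.
\end{lemma}
\begin{proof}
At a point of $C-\Gamma$, the $1$-jet of $g$ and the value of $f$ can be prescribed freely. So being singular at a given point above it imposes $2r+3$ conditions on $(f,g)$. The total space has dimension $2r+2$, so there is no such singular point.

Near a point of $\Gamma-o$, let $u_1, \dots, u_r$ be local equations of $\Gamma$ in $C$, and write $g=\sum u_a g_a$. Above $\Gamma$ we have $t=0$ or $t=f$. The singular points there are therefore given by $t=f=g_1=\cdots=g_r=0$. The triples consisting of $(f,g)$ and such a point form a vector bundle over $\Gamma-o$. Its total space is irreducible, of the same dimension as the space of pairs. This gives finiteness and transitivity.

The $1$-jets of $f, g_1, \dots, g_r$ on $\Gamma$ can also be prescribed freely. Hence, for the generic pair, these functions are local coordinates on $\Gamma$ at each singular point. Then $t$, $t-f$, the $u_a$ and the $g_a$ are local coordinates on the total space. In them $W_0$ is the nondegenerate quadric cone $t(t-f)=\sum u_a g_a$.
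\end{proof}

Let $W$ be the blow-up of $W_0$ at its nodes. It is projective and smooth of dimension $2r+1$. The exceptional divisor $Q=Q_1\sqcup\cdots\sqcup Q_s$ is a union of smooth quadrics, disjoint from $E$. The map $W\Map C$ contracts the components of $E+Q$, which have ample conormal bundles, and is quasi-finite elsewhere. So
$$
L = H-\delta(E+Q)
$$
is ample for all small rational $\delta>0$.

Let $\Gamma'$ and $\Gamma''$ be the closures in $W$ of the general parts of the sheets $t=0$ and $t=f$ above $\Gamma$. Put
$$
w = \Gamma'-\Gamma''+bh^{r-1}(E'-E'') \in H^{2r}(W).
$$
This algebraic class is $G$-invariant and $\sigma w=-w$. It restricts to $z$ on $E'$ and to $-z$ on $E''$. Its restriction $y_i$ to $Q_i$ is the difference of the two $r$-planes $t=u_1=\cdots=u_r=0$ and $t-f=u_1=\cdots=u_r=0$. These belong to opposite rulings. Hence $y_i^2 = 2(-1)^r$, and $y_i$ spans $H^{2r}(Q_i)^-$. Here a minus sign denotes the $(-1)$-eigenspace of $\sigma$. Let
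$$
V = \{\, v\in H^{2r}(W)^- : h\cdot v|_E = 0 \,\}, \qquad \mbox{so that } w\in V .
$$

\begin{lemma}
\label{lem_inject}
Restriction to $Q$ embeds $V$ in $\bigoplus_i \Ql\, y_i$.
\end{lemma}
\begin{proof}
Let $v\in V$ restrict to zero on $Q$. Let $R\subset W$ be the divisor $2t-f=0$. It contains $Q$ and misses $E$, and $\sigma$ is the identity on $R-Q$. So $H^{\ast}_c(R-Q)^-=0$, and $v|_R=0$. Thus $v$ comes from $H^{2r}_c(W-R)$.

Since $(2t-f)^2=f^2+4g$, the variety $W-R$ has a proper map $\rho$ to the affine open subset $C'\subset C$ on which $f^2+4g\neq 0$. This map is finite away from $o$, and its fibre over $o$ is $E$. Artin's vanishing theorem \cite[XIV, Cor. 3.2]{sga4} gives $H^{2r+2}(C', \rho_{\ast}\Ql)=0$. By the Leray spectral sequence, $H^{2r+2}(W-R)\Map H^{2r+2}(E)$ is then injective. Dually, the Gysin map $H^{2r-2}(E)\Map H^{2r}_c(W-R)$ is surjective.

So $v$ is the Gysin image of some $a\in H^{2r-2}(E)$, and $v|_E=-ha$. As $v\in V$, we have $h^2a=0$. Hard Lefschetz on $X$ gives $a=0$.
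\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_pos}]
We may assume $z\neq 0$. Then $w\neq 0$, and $s>0$ by Lemma \ref{lem_inject}.

By the Lefschetz decomposition on $X$, the space $H^{2r}(W)^-$ is the sum of $V$ and the Gysin image of $H^{2r-2}(E)^-$. The classes $E\cdot w$ and $L\cdot w$ lie in the dual space $H^{2r+2}(W)^-$. They restrict to zero on $E$, since $hz=0$. So they are determined by the linear forms they define on $V$, and these forms are $G$-invariant.

The group $G$ permutes the $y_i$ transitively. By Lemma \ref{lem_inject}, it acts on $V$ through a finite group, with $V^G=\Ql\, w$. An invariant linear form on $V$ is therefore determined by its value at $w$. We conclude that
\begin{equation}
\label{eq_mu}
E\cdot w = \mu\, L\cdot w \quad\mbox{with}\quad \mu = \frac{E\cdot w^2}{L\cdot w^2} = \frac{2z^2}{L\cdot w^2}\in\Q ,
\end{equation}
provided that $L\cdot w^2\neq 0$.

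The divisor $R$ has class $NH$. The function $2t-f=t+(t-f)$ is a nonzero linear form in our coordinates at each node, so $R$ contains each $Q_i$ with multiplicity one. Its other components are fixed pointwise by $\sigma$, so $w$ restricts to zero on them. Hence
$$
N H\cdot w^2 = Q\cdot w^2 = 2s(-1)^r .
$$
For small $\delta$ we thus have $(-1)^r L\cdot w^2>0$. Proposition \ref{prop_eigen} and (\ref{eq_mu}) now give $(-1)^r z^2\ge 0$.
\end{proof}

The proof does not show that $z^2=0$ implies $z=0$, which is the remaining part of the standard conjecture.

\subsection{Jordan blocks}
\label{sec_blocks}
Let $\nu$ be a nilpotent endomorphism of a finite-dimensional vector space $U$ in characteristic zero. For $m\ge 1$ put
$$
M_m = (\ker\nu\cap\im\nu^{m-1})/(\ker\nu\cap\im\nu^m).
$$
Its dimension is the number of Jordan blocks of size $m$. We use two standard facts (see \cite[IV, \S\S 1--2]{ss}).

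First, the centralizer $\End_{\nu}(U)$ maps onto $\prod_m\End(M_m)$, and
\begin{equation}
\label{eq_trace}
\Tr(c\mid U) = \sum_m m\,\Tr(c\mid M_m) \qquad \mbox{for } c\in\End_{\nu}(U).
\end{equation}
In particular, the kernel of this surjection is the radical of the form $\Tr(cc'\mid U)$.

Second, suppose that $\nu$ is skew-adjoint for a nondegenerate symmetric form on $U$. Then $(\nu^{m-1}a, \nu^{m-1}b)\mapsto\langle a, \nu^{m-1}b\rangle$ is a nondegenerate form on $M_m$, and it is alternating when $m$ is even. The surjection above is compatible with adjoints.

\subsection{Main theorem for proper smooth varieties}

We return to $k=\Fq$. Any prime may now be equal to $p$.

\begin{proposition}
\label{prop_main}
Let $Y/k$ be projective and smooth, and let $\ell$ be a prime. Assume either
\begin{enumerate}
\item[(a)] $T_{\ell}(Y\times Y)$ and $I_{\ell}(Y\times Y)$, or
\item[(b)] $T_{\ell'}(Y\times Y)$ for every prime $\ell'$.
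\end{enumerate}
Then for every $r$, each Jordan block of $\Frob_q$ on $H^{2r}_{\ell}(Y)$ with eigenvalue $q^r$ has odd size.
\end{proposition}
\begin{proof}
Let $d=\dim Y$. By the Lefschetz decomposition, it is enough to treat the primitive part of $H^{2r}_{\ell}(Y)$ for $2r\le d$.

\textit{The spaces.} For each prime $\ell'$, let $\widetilde U_{\ell'}$ be the generalized eigenspace for $q^r$ in the primitive part of $H^{2r}_{\ell'}(Y)$. The symmetric form $\langle a,b\rangle = a\cdot b\cdot h^{d-2r}$ is nondegenerate on it, and the nilpotent operator $\nu=\log(q^{-r}\Frob_q)$ is skew-adjoint.

For $\ell'\neq p$, put $U_{\ell'}=\widetilde U_{\ell'}$. For $\ell'=p$, the semilinear operator $p^{-r}F\exp(-\nu/e)$ has $e$-th power equal to $1$. Its fixed vectors form a $\Q_p$-structure $U_p$ on $\widetilde U_p$, to which $\nu$ and the form descend. In all cases, the Tate classes in $\widetilde U_{\ell'}$ are $\ker(\nu\mid U_{\ell'})$, and the endomorphisms commuting with Frobenius (with $F$, if $\ell'=p$) are $\End_{\nu}(U_{\ell'})$. Let $M_{m,\ell'}$ be the spaces of \S\ref{sec_blocks}. We have to show that $M_{m,\ell}=0$ for $m$ even.

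\textit{The algebra.} We identify two correspondences if they act in the same way for all $\ell'$. The orthogonal projector of $H^{2r}_{\ell'}(Y)$ onto its primitive part is $1-h\Lambda_{2r-2}h^{d-2r+1}$ (the identity if $r=0$). Composing it with a rational polynomial in $\Frob_q$, we get an algebraic correspondence $\pi$ with the following property: for every $\ell'$, it projects $H^{2r}_{\ell'}(Y)$ orthogonally onto $\widetilde U_{\ell'}$, and it kills the other degrees.

Let $\calC$ be the $\Q$-algebra of algebraic correspondences $c$ of degree $0$ over $k$ with $c=\pi c\pi$. It has the involution $c^{\dagger}=\Lambda_{2r}\circ{}^tc\circ h^{d-2r}$, which is the adjoint on every $U_{\ell'}$. By Theorem \ref{thm_km}, $\Tr(c)=\Tr(c\mid U_{\ell'})$ is rational and independent of $\ell'$. Let $\calN$ be the radical of the form $\Tr(cc')$. It is an ideal stable under $\dagger$, and we put $B=\calC/\calN$.

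Suppose that $T_{\ell'}(Y\times Y)$ holds. Then $\calC\otimes\Q_{\ell'}$ maps onto $\End_{\nu}(U_{\ell'})$. The radical of a bilinear form commutes with extension of scalars, so
\begin{equation}
\label{eq_split}
B\otimes\Q_{\ell'} \simeq \prod_m\End(M_{m,\ell'}).
\end{equation}
This applies to $\ell'=\ell$, so $B$ is finite-dimensional and semisimple. There is a unique $\gamma\in B$ such that $\Tr(c)=\Trd(\gamma c)$ for all $c$, where $\Trd$ is the reduced trace to $\Q$. By (\ref{eq_trace}), $\gamma$ is the scalar $m$ in the $m$-th factor of (\ref{eq_split}). Its eigenspaces give a decomposition $B=\prod_m B_m$, with $B_m\otimes\Q_{\ell'}\simeq\End(M_{m,\ell'})$ whenever $T_{\ell'}(Y\times Y)$ holds. Each nonzero $B_m$ is central simple over $\Q$ and stable under $\dagger$.

\textit{Each $B_m$ is split.} In case (b) it is split at every finite prime, hence split by the reciprocity law for the Brauer group of $\Q$.

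In case (a), the statements $T_{\ell}$ and $I_{\ell}$ pass to $Y$, because pullback to $Y\times Y$ has an algebraic left inverse. So $A=\pi A^r_{\ell}(Y)$ is a $\calC$-module with $A\otimes\Ql=\ker(\nu\mid U_{\ell})$. The composition factors of $\ker\nu$ are the nonzero $M_{m,\ell}$, each occurring once. Hence the semisimplification of $A$ is a $B$-module, and its $B_m$-part has dimension $\dim M_{m,\ell}$ over $\Q$. A central simple algebra is split if it has a module whose dimension equals its degree.

\textit{The involution is positive.} Let $c\in\calC$, and compute at any prime $\ell'\neq p$. Let $(u_i)$ be a basis of $U_{\ell'}$ and $(u_i^{\vee})$ the dual basis. The algebraic correspondence $c\circ\Lambda_{2r}$ has class $\sum_i u_i^{\vee}\otimes cu_i$. Let $Y'\subset Y_{\bar k}$ be a smooth linear section of dimension $2r$, and let $z$ be the restriction of this class to $Y'\times Y'$.

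The Gysin map $H^{2r+2}(Y')\Map H^{2d-2r+2}(Y_{\bar k})$ is injective by weak Lefschetz. So $h$ kills the restriction to $Y'$ of any primitive class of degree $2r$, and $(h\otimes 1+1\otimes h)z=0$. The codimension $2r$ of $z$ is even, so Theorem \ref{thm_pos} gives
$$
\Tr(c^{\dagger}c) = \sum_{i,j}\langle u_i^{\vee},u_j^{\vee}\rangle\langle cu_i,cu_j\rangle = z^2\ge 0 .
$$
The symmetric form $\Tr(c^{\dagger}c')$ is nondegenerate on $B$, so it is positive definite there.

\textit{Conclusion.} Suppose that $m$ is even and $M_{m,\ell}\neq 0$. Since $B_m$ is split, it contains an element $c$ of rank one. The image of $c$ in $M_{m,\ell}$ is a line, which is isotropic because the form is alternating. So $c^{\dagger}c=0$, contradicting positivity.
\end{proof}

\begin{theorem}
\label{thm_main}
Let $k$ be a finite field and $\ell$ a prime. Assume either that $T_{\ell}$ and $I_{\ell}$ hold for all projective smooth varieties over $k$, or that $T_{\ell'}$ holds for all of them and all primes $\ell'$, including $p$. Then for any proper smooth variety $X/k$ and any $i$, every Jordan block of $\Frob_q$ on $H^i_{\ell}(X)$ has odd size.
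\end{theorem}
\begin{proof}
By Chow's lemma and de Jong's theorem \cite[Th. 4.1]{dejong}, $H^i_{\ell}(X)$ is a Frobenius-stable direct summand of the cohomology of a projective smooth variety (see \cite[\S 1]{suh}). So we may assume that $X$ is projective. We may also assume $i\ge 1$.

Consider a block of size $m$ with eigenvalue $\alpha$. The algebraic integer $q^i/\alpha$ is a Weil number of weight one for $\mathbb{F}_{q^i}$. By Honda's theorem \cite{honda}, it is a Frobenius eigenvalue on $H^1$ of an abelian variety over that field. As in \cite[\S 2]{milne94}, let $A_0$ be the Weil restriction of this abelian variety to $k$. Then $H^1_{\ell}(A_0)$ has an eigenvalue $\beta$ with $\beta^i=q^i/\alpha$. So $q^i/\alpha$ is an eigenvalue on $H^i_{\ell}(A_0^i)$, where Frobenius is semisimple.

By the K\"unneth formula, $H^{2i}_{\ell}(X\times A_0^i)$ has a block of size $m$ with eigenvalue $q^i$. Proposition \ref{prop_main} shows that $m$ is odd.
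\end{proof}

For a given projective $X$, the proof uses the conjecture only for the products of $X\times X$ with finitely many abelian varieties.

\section{Application and refinement}

\subsection{Modular forms}
An endomorphism of a plane that is not semisimple has a block of size two. So under the hypothesis of Theorem \ref{thm_main}, Frobenius is semisimple on every stable direct summand of dimension two. In particular:

\begin{corollary}
\label{cor_hecke}
Assume the hypothesis of Theorem \ref{thm_main} for $k=\mathbb{F}_p$ and $\ell=p$. Let $f$ be a cuspidal newform of weight $\kappa\ge 2$, of level prime to $p$, with character $\chi$ and $p$-th Hecke eigenvalue $a_p$. Then
$$
T^2-a_pT+\chi(p)p^{\kappa-1}
$$
has distinct roots. Equivalently, $|a_p|<2p^{(\kappa-1)/2}$.
\end{corollary}
\begin{proof}
By Scholl \cite{scholl}, the crystalline realization of the motive of $f$ is, after extension of scalars, a two-dimensional Frobenius-stable direct summand of $H^{\kappa-1}_p$ of a projective smooth Kuga-Sato variety over $\mathbb{F}_p$. Frobenius is therefore semisimple on it. Coleman and Edixhoven \cite[Th. 3.1]{ce} proved that this semisimplicity excludes a double root. The last assertion follows because both roots have absolute value $p^{(\kappa-1)/2}$.
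\end{proof}

For $\kappa=2$ the conclusion is unconditional \cite{ce}.

\subsection{Open varieties}
The property of having only blocks of odd size is stable under tensor products. So one cannot deduce semisimplicity from Theorem \ref{thm_main} by taking products. Removing subvarieties has a different effect.

\begin{theorem}
\label{thm_open}
For $\ell\neq p$, the following are equivalent, without any conjecture being assumed.
\begin{enumerate}
\item[(i)] $\Frob_q$ is semisimple on $H^{\ast}_{\ell}(X)$ for every projective smooth $X/k$.
\item[(ii)] For every smooth variety $V/k$ and every $r$, all Jordan blocks with eigenvalue $q^r$ on $H^{2r}(V_{\bar k},\Ql)$ have odd size.
\item[(iii)] For all such $V$ and $r$, the number of these blocks that have even size is even.
\end{enumerate}
\end{theorem}
For proper $V$, the statement in (iii) holds by the theorem of Sun and Zheng \cite{sunzheng}.
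\begin{proof}
Assume (i). By \cite[Th. 4.1]{dejong}, the cohomology of $V$ embeds in that of an open subset of a projective smooth variety $X$. By \cite[\S 3.3]{weil2}, the part of weight $2r$ in $H^{2r}$ of this open subset is a quotient of $H^{2r}_{\ell}(X)$. This gives (ii), and (ii) clearly implies (iii).

Assume (iii), and let $X$ be projective and smooth of dimension $d$. Write $\Phi$ for $\Frob_q$ on $H^{\ast}_{\ell}(X)$. Let $Z_j\subset X\times X$ be the graph of the $j$-th power of Frobenius. Let $U_j$ be the generalized eigenspace for $q^d$ in $H^{2d}$ of the complement of $Z_0\cup\cdots\cup Z_{j-1}$, and put $\tau=q^{-d}\Frob_q-1$ on it. The cohomology with supports in this union is spanned by the geometric components in degree $2d$, and has weights $>2d$ in degree $2d+1$. We may take $X$ connected, so that each $Z_j$ is irreducible over $k$. Then
$$
U_j = U_0/\langle Z_0, \dots, Z_{j-1}\rangle .
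$$

Suppose that the class of $Z_j$ is nonzero in $U_j$ and lies in $\im\tau^{m-1}$ but not in $\im\tau^m$. Passing to $U_{j+1}$ replaces one block of size $m$ by one of size $m-1$. If $m\ge 2$, this changes the parity of the number of blocks of even size. By (iii), the class of $Z_j$ in $U_j$ is therefore either zero or outside $\im\tau$. It follows that the span of all the $Z_j$ in $U_0$ meets $\im\tau$ only in $0$. Indeed, given a nonzero element of the intersection, consider the least $j$ for which it lies in $\langle Z_0, \dots, Z_j\rangle$.

Identify $H^{2d}_{\ell}(X\times X)$ with $\bigoplus_i\End(H^i_{\ell}(X))$, so that $q^{-d}\Frob_q$ acts as conjugation by $\Phi$. The nilpotent part $\Phi_{\mathrm{nil}}$ of $\Phi$ is a polynomial in $\Phi$, so it lies in the span of the $Z_j$. In a Jordan basis there is a diagonal operator $\theta$ with $\Phi\theta-\theta\Phi=\Phi_{\mathrm{nil}}$. Then
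$$
\Phi_{\mathrm{nil}} = \Phi(\theta\Phi)\Phi^{-1}-\theta\Phi
$$
lies in $\im\tau$. Hence $\Phi_{\mathrm{nil}}=0$.
\end{proof}

The proof of Theorem \ref{thm_main} does not extend to open varieties, because Theorem \ref{thm_pos} depends on the hard Lefschetz theorem.

\begin{thebibliography}{99}

\bibitem{ancona} G. Ancona, \textit{Standard conjectures for abelian fourfolds}, Invent. Math. \textbf{223} (2021), 149--212.

\bibitem{andre} Y. Andr\'e, \textit{On the observability of Galois representations and the Tate conjecture}, arXiv:2303.06549.

\bibitem{sga4} M. Artin, A. Grothendieck and J.-L. Verdier, \textit{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4)}, tome 3, Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem{ce} R. Coleman and B. Edixhoven, \textit{On the semi-simplicity of the $U_p$-operator on modular forms}, Math. Ann. \textbf{310} (1998), 119--127.

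\bibitem{weil2} P. Deligne, \textit{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{fulton} W. Fulton, \textit{Introduction to toric varieties}, Ann. of Math. Studies \textbf{131}, Princeton Univ. Press, 1993.

\bibitem{gm} H. Gillet and W. Messing, \textit{Cycle classes and Riemann-Roch for crystalline cohomology}, Duke Math. J. \textbf{55} (1987), 501--538.

\bibitem{honda} T. Honda, \textit{Isogeny classes of abelian varieties over finite fields}, J. Math. Soc. Japan \textbf{20} (1968), 83--95.

\bibitem{dejong} A. J. de Jong, \textit{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem{km} N. Katz and W. Messing, \textit{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. \textbf{23} (1974), 73--77.

\bibitem{kleiman} S. Kleiman, \textit{Algebraic cycles and the Weil conjectures}, in: Dix expos\'es sur la cohomologie des sch\'emas, North-Holland, 1968, 359--386.

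\bibitem{kleiman2} S. Kleiman, \textit{Geometry on Grassmannians and applications to splitting bundles and smoothing cycles}, Publ. Math. IH\'ES \textbf{36} (1969), 281--297.

\bibitem{milne94} J. S. Milne, \textit{Motives over finite fields}, in: Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994, 401--459.

\bibitem{milne26} J. S. Milne, \textit{On the Hodge, Tate, and standard conjectures for abelian varieties} (a report on two preprints of OpenAI), arXiv:2612.32557.

\bibitem{moonen} B. Moonen, \textit{A remark on the Tate conjecture}, J. Algebraic Geom. \textbf{28} (2019), 599--603.

\bibitem{scholl} A. J. Scholl, \textit{Motives for modular forms}, Invent. Math. \textbf{100} (1990), 419--430.

\bibitem{ss} T. A. Springer and R. Steinberg, \textit{Conjugacy classes}, in: Seminar on algebraic groups and related finite groups, Lecture Notes in Math. \textbf{131}, Springer, 1970, 167--266.

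\bibitem{suh} J. Suh, \textit{Symmetry and parity in Frobenius action on cohomology}, Compos. Math. \textbf{148} (2012), 295--303.

\bibitem{sunzheng} S. Sun and W. Zheng, \textit{Parity and symmetry in intersection and ordinary cohomology}, Algebra Number Theory \textbf{10} (2016), 235--307.

\bibitem{tate} J. Tate, \textit{Conjectures on algebraic cycles in $\ell$-adic cohomology}, in: Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, Amer. Math. Soc., 1994, 71--83.

\bibitem{thomas} R. P. Thomas, \textit{Nodes and the Hodge conjecture}, J. Algebraic Geom. \textbf{14} (2005), 177--185.

\end{thebibliography}

\end{document}
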